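# The Berry–Esseen theorem for Breuer–Major sums

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a stationary Gaussian sequence or lattice field with summable covariance. We prove that normalized sums of $f(X_j)$ are within $O(n^{-1/2})$ of the normal law in Kolmogorov distance for every measurable $f$ with a finite third moment. No smoothness, mixing or non-determinism is assumed. Under a mild spectral condition we also treat long memory and every Hermite rank, and obtain the optimal exponent throughout the Breuer–Major range.

## 1. Introduction and results

Let $(X_j)_{j\in\mathbb Z^\nu}$ be a centered stationary Gaussian field with covariance $\rho$ and $\rho(0)=1$. Let $\mathcal N$ be a standard normal variable, independent of everything else, with law $\gamma$. Suppose that $f=\sum_{q\ge d}c_qH_q/\sqrt{q!}\in L^2(\gamma)$ has Hermite rank at least $d\ge1$. For $\Lambda\subset\mathbb Z^\nu$ with $n$ elements, put
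$$S=\sum_{j\in\Lambda}f(X_j),\qquad F=S/\sqrt{\operatorname{Var}S}.$$
If $\rho\in\ell^d$, the Breuer–Major theorem [BM] says that $S/\sqrt n$ is asymptotically normal along cubes. We always assume that
$$\operatorname{Var}S\ge2\sigma_0^2n\quad\text{for a fixed }\sigma_0>0.$$
This holds for large cubes whenever the limit is nondegenerate. All constants, including those in $\lesssim$, depend only on $\rho,f,d,\nu,\sigma_0$.

### Previous results

Second order Poincaré inequalities [C, NPR] gave the rate exponent $1/4$ for smooth $f$. Vidotto [V] reached $n^{-1/2}$ for $f\in C^2$, under moment conditions and a condition on a moving-average kernel. The best later bounds, for $\nu=1$ and in total variation, are as follows. Write $\Sigma_s=\sum_{|k|<n}|\rho(k)|^s$, and $\mathbb D^{k,p}$ for the Gaussian Sobolev spaces.

* For $\rho\in\ell^1$, Nourdin, Peccati and Yang [NPY] obtain $n^{-1/2}$ when $f\in\mathbb D^{1,4}$.
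* For rank 2, Nualart and Zhou [NZ] obtain $n^{-1/2}\Sigma_{3/2}^2$ when $f\in\mathbb D^{6,8}$. Nourdin, Nualart and Peccati [NNP] obtain the slower rate $n^{-1/2}(\Sigma_1^{1/2}+\Sigma_{4/3}^{3/2})$ when $f\in\mathbb D^{1,4}$. See also [KN].
* For rank $d\ge3$, [NZ] gives upper bounds when $f\in\mathbb D^{3d-2,4}$. Exact rates are known for a single Hermite polynomial [BBNP, NP2].

For measurable $f$, the bounds of [NPP, BS] truncate the Hermite expansion and can decay arbitrarily slowly. For sojourn times of continuous fields, truncation gives logarithmic rates [P]. Berry–Esseen theorems under weak dependence [T, J] require quantitative mixing or a Bernoulli-shift representation with decaying coefficients. Summability of $\rho$ provides neither, and even allows $X$ to be deterministic.

### New results

**Theorem 1.** *If $\rho\in\ell^1$ and $f\in L^3(\gamma)$ is centered, then $d_K(F,\mathcal N)\le Cn^{-1/2}$.*

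Already for independent variables, neither the rate nor the moment exponent 3 can be improved.

For long memory we use the following condition.

**(S)** For every $\eta>0$ there are covariance functions $\rho_Z,\rho_W$ with $\rho=\rho_Z+\rho_W$, $\rho_Z\in\ell^1$ and $\|\rho_W\|_{\ell^d}\le\eta$.

Condition (S) is trivial if $\rho\in\ell^1$. For $\rho\in\ell^d$ it holds whenever $X$ has a spectral density that is continuous off a finite set (Section 7). This covers fractional Gaussian noise and FARIMA processes.

Let $R_a=(\rho(j-l)^a)_{j,l\in\Lambda}$ and
$$r_2=\frac{\|R_1\|_{HS}}n,\qquad r_3=\max\frac{|\operatorname{Tr}(R_aR_bR_c)|}{n^{3/2}},\qquad r_4=\max\frac{\operatorname{Tr}\big((R_aR_b)^2\big)}{n^2}.$$
The maxima are over indices in $\{1,\dots,d-1\}$, any two of which have sum at least $d$. For $d=1$ set $r_3=r_4=0$. Always $r_2\ge n^{-1/2}$, and $r_2\asymp n^{-1/2}$ if $\rho\in\ell^2$.

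**Theorem 2.** *Let $\rho\in\ell^d$ satisfy (S), and let $f\in L^3(\gamma)$ have rank at least $d$.*

1. *$d_K(F,\mathcal N)\le C(r_2+r_3+r_4)$.*
2. *If $f\in\mathbb D^{1,4}$, the same bound holds in total variation.*
3. *If $d=2$ and $c_2\ne0$, then*
$$c\,n^{-3/2}\operatorname{Tr}(R_1^3)-Cn^{-1/2}\le d_K(F,\mathcal N)\le C\,n^{-3/2}\operatorname{Tr}(R_1^3).$$

**Corollary 3.** *In Theorem 2, let $\nu=1$, $\Lambda=\{1,\dots,n\}$, $d\ge2$ and $|\rho(k)|\lesssim|k|^{-\zeta}$ with $\zeta>1/d$. Then $d_K(F,\mathcal N)\lesssim n^{-\mathfrak e}$, apart from logarithmic factors at finitely many values of $\zeta$, where*
$$\mathfrak e=\begin{cases}\min\{\frac12,\ \zeta,\ \frac32(d\zeta-1)\},&d\text{ even},\\[2pt] \min\{\frac12,\ \zeta,\ 2(d\zeta-1)\},&d\text{ odd}.\end{cases}$$
*This exponent is optimal for every $d$ and $\zeta$.*

For example, when $d=2$ and $\zeta=3/4$, [NNP] gives $n^{-3/8}$. We obtain $n^{-1/2}$ for the same functions in total variation, and for all of $L^3$ in Kolmogorov distance. Note that [NZ, NNP] do not need (S), and that we treat only discrete parameter sets.

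### Method

We deform the covariance so that the field acquires a white-noise component, while all correlations at distance at most $L$ stay exactly fixed. The Gaussian interpolation formula then involves only pairs of weakly correlated sites. For such pairs, derivatives of $f$ are replaced by a martingale square function. This estimates the characteristic function up to a small power loss, which a large-sieve argument removes.

We assume that $n$ is large, since the theorems are otherwise trivial.

## 2. The covariance path

Since $\rho(k)\to0$, we have $\rho_*:=\sup_{k\neq0}|\rho(k)|<1$. Put
$$\delta=\frac1{1000d},\quad\theta=\frac\delta{10},\quad\omega(y)=e^{\theta y^2},\quad c_0=\frac{1-\rho_*}4,\quad\kappa_0=\frac2{\theta c_0^2}.$$
Fix $\eta>0$ with $200d\kappa_0\eta<1$ and $\eta^d\|f\|_2^2\le\sigma_0^2$. By (S) we may write $X=W+Z$, where $W,Z$ are independent with covariances $\rho_W,\rho_Z$. **For Theorem 1, take $d=1$ and $W=0$.**

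Write $E_W$ for conditional expectation given $W$, and set $M=E_WS$ and $s^2=\operatorname{Var}_WS$. Then
$$\operatorname{Var}M=\sum_qc_q^2\sum_{j,l\in\Lambda}\rho_W(j-l)^q\le\sigma_0^2n,\qquad\text{so}\qquad Es^2\ge\sigma_0^2n. \tag{1}$$

**Lemma 4.** *There are $L$ and a finitely supported covariance $\rho'$ with strictly positive spectral density such that $\rho'(k)=\rho_Z(k)$ for $|k|\le L$, and $|\rho'(k)|,|\rho_Z(k)|\le\theta/8$ for $|k|>L$.*

*Proof.* Put $a=\theta/16$, and choose $L$ with $|\rho_Z(k)|\le a$ for $|k|>L$. In the space of even sequences on $\{|k|\le L\}$, let $\mathcal C$ be the convex cone of restrictions of covariances whose spectral density is a strictly positive trigonometric polynomial.

The restriction of $\rho_Z$ is interior to $\mathcal C$. Otherwise, separation gives a nonzero trigonometric polynomial $P\ge0$ with $\int Pw_Z\le0$, where $w_Z\not\equiv0$ is the continuous spectral density of $Z$. This is impossible because $P>0$ almost everywhere.

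Let $\rho_m$ be the covariance of the $m$-th Fejér mean of $w_Z$. Then $(\rho_Z-(1-a)\rho_m)/a\to\rho_Z$ pointwise. For large $m$ its restriction therefore lies in $\mathcal C$, and so equals the restriction of a covariance $\rho''$ of the above kind. Take $\rho'=(1-a)\rho_m+a\rho''$, and use $|\rho_m|\le|\rho_Z|$ and $|\rho''|\le\rho_Z(0)\le1$. ∎

Let $\Gamma=\rho'-\rho_Z$. It is summable and **vanishes on $\{|k|\le L\}$**. Let $0<\varepsilon\le c_0$ be smaller than the minimum of the spectral density of $\rho'$. Take $Z''$ with covariance $\rho'-\varepsilon1_{\{0\}}$ and a standard white noise $\xi$, independent of each other and of $(W,Z)$. For $u\in[0,1]$ set
$$V^u=\sqrt{1-u}\,Z+\sqrt u\,Z'',\qquad Y^u=W+V^u,\qquad X^u=Y^u+\sqrt{\varepsilon u}\,\xi .$$
We drop the superscript when $u$ is understood. The covariance of $V^u$ is $C_u=\rho_Z+u(\Gamma-\varepsilon1_{\{0\}})$. The law of $X_j^u$ given $W$ does not depend on $u$.

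For $j\ne l$, our choices give $\operatorname{Cov}\big((V_j,V_l)\big)\ge c_0I$. For $|j-l|>L$, the correlation of $Y_j$ and $Y_l$ is at most $\theta/2$ in absolute value. The formula for the bivariate normal density then gives
$$E[h(Y_j)\tilde h(Y_l)]\lesssim E[(h\omega)(Y_j)]\,E[(\tilde h\omega)(Y_l)]\qquad(h,\tilde h\ge0,\ |j-l|>L).\tag{2}$$

For any function $h$, write $h_u(y)=Eh(y+\sqrt{\varepsilon u}\,\mathcal N)$.

## 3. Preliminary estimates

**Lemma 5.** *There is $K\ge1$, independent of $\varepsilon$ and $u$, with the following properties.*

*(a) Fix $k$. If $F_j$ is a function of $W$ and $(V_j,V_{j+k},\xi_j,\xi_{j+k})$, then $\operatorname{Var}_W\sum_jF_j\le K\sum_jE_W|F_j|^2$.*

*(b) If $0\le h\le1$, then $E_W\prod_jh(Y_j)\le\exp\big(-K^{-1}\sum_jE_W[1-h(Y_j)]\big)$.*

*Proof.* (a) Let $P_j$ be the orthogonal projection, in the Gaussian space, onto the span of the listed $V$ and $\xi$ variables. Their Gram matrices (without repetitions if $k=0$) are bounded below by $c_0$, and $\|C_u\|_{\ell^1}$ is bounded. Hence $\sum_jP_j\le K$. For $q\ge1$ it follows that $\sum_jP_j^{\otimes q}\le\sum_jP_j\otimes I\le K$. By duality this proves the inequality in each chaos, and we sum over $q$.

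(b) Enlarge $K$ so that the covariance matrix of $V$ is at most $K$ times its diagonal. Under this condition, the Gaussian Hölder inequality [CDP, Theorem 1] states that $E_W\prod h(Y_j)\le\prod(E_Wh(Y_j)^K)^{1/K}$. Now use $h^K\le h$. ∎

Call a random variable **$a$-regular** if it equals $\sum_{j,l\in\Lambda}h_{jl}(W_j,W_l)$, where
$$|\nabla^mh_{jl}(w)|\le a_{j-l}\,e^{\kappa_0|w|^2}\quad(m=0,1,2),\qquad\sum_ka_k\le a.$$

**Lemma 6.** *(a) For a fixed polynomial $\pi$, the function $w\mapsto\pi(w)E[h(Y_j,Y_l)\mid(W_j,W_l)=w]$ and its first two derivatives are bounded by*
$$Ce^{\kappa_0|w|^2}E\big[|h(Y_j,Y_l)|\,\omega(Y_j)^{1/2}\omega(Y_l)^{1/2}\big].$$

*(b) If $U$ is $a$-regular, then*
$$\|U-EU\|_{16d}\lesssim a(n\|R_1\|_{op})^{1/2}\lesssim a\,n^{1-1/(2d)}.$$
*The projection of $U$ on the chaoses of order at least 2 has $L^2$ norm $\lesssim a\|R_1\|_{HS}$.*

*Proof.* (a) Let $\varphi_V,\varphi_Y$ be the densities of $(V_j,V_l)$ and $(Y_j,Y_l)$, taken in one dimension if $j=l$. The second covariance matrix dominates the first. Hence $\varphi_V(y-w)\lesssim\varphi_Y(y)e^{|y||w|/c_0}$. Derivatives contribute polynomial factors. Conclude using $|y||w|/c_0\le\theta|y|^2/4+\kappa_0|w|^2/2$.

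(b) By the choice of $\eta$, each $\partial U/\partial W_j$ has $L^{16d}$ norm $\lesssim a$. The covariance matrix of $W$ on $\Lambda$ is at most $R_1$. The first inequality thus follows from the Gaussian Poincaré inequality in $L^{16d}$. Hölder's inequality on the rows gives $\|R_1\|_{op}\lesssim n^{1-1/d}$.

The last norm is at most $\|D^2U\|_2$, where $D$ is the Malliavin derivative. By stationarity, the terms with $j-l=k$ contribute at most $Ca_k(\sum_{j,j'\in\Lambda}\rho_W(j-j')^2)^{1/2}\le Ca_k\|R_1\|_{HS}$. ∎

For a frequency $t$, put $g=e^{itf}$ and $\tau=|t|\sqrt n$, and define
$$G_j=g_u(Y_j),\qquad G_j'=g_u'(Y_j),\qquad\alpha_j=G_j'\,\overline{g(X^u_j)},$$
$$v(u)=E|f(X^u_j)-f_u(Y_j)|^2,\qquad v_t(u)=E(1-|G_j|^2),\qquad x(t,u)=nv_t(u),$$
$$J=E\big[|\alpha_j|^2\omega(Y_j)\big]+t^2,\qquad\tilde J=E\big[|\partial_t\alpha_j|^2\omega(Y_j)\big]+1.$$
Itô's isometry, for a Brownian motion started at $W_j$, gives
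$$E_W(1-|G_j|^2)=\varepsilon\int_0^uE_W|g_z'(Y_j^z)|^2\,dz.\tag{3}$$
In particular $x(t,\cdot)$ is continuous and nondecreasing. The same holds for $v$.

The Hermite expansion gives $v(u)\ge\varepsilon u\|f\|_2^2$ and $\varepsilon u\operatorname{Var}_\gamma g\le v_t(u)\le\operatorname{Var}_\gamma g$. From now on $0<t\le t_0$, where $t_0\le1$ is so small that $\operatorname{Var}_\gamma g\asymp t^2$. Thus
$$u\tau^2\lesssim x(t,u)\lesssim\tau^2.\tag{4}$$

The next lemma replaces differentiability of $f$.

**Lemma 7.** *With integrals taken in the path parameter,*
$$\int_0^uJ\lesssim n^{-1}\tau^{2\delta}x(t,u)^{1-\delta},\qquad\int_0^u\tilde J\lesssim v(u)^{1-\delta}+v_t(u)^{1/6},$$
$$\int_0^1E\big[|f_z'(Y_j^z)|^2\omega(Y_j^z)\big]dz\lesssim1.$$

*Proof.* Let $B$ be a standard Brownian motion. Then $(Y_j^z,X_j^z)$ has the law of $(B_{1-\varepsilon z},B_1)$, and $\omega^*=\sup_{s\le1}\omega(B_s)$ belongs to $L^{3/\delta}$. For $h\in L^3(\gamma)$,
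$$Q_h=\varepsilon\int_0^u|h_z'(B_{1-\varepsilon z})|^2dz$$
is the quadratic variation of a martingale with total increment $\Delta_h=h(B_1)-h_u(B_{1-\varepsilon u})$. Let $1/q=(1-\delta)/2+\delta/3$. The Hölder and Burkholder–Davis–Gundy inequalities give
$$E[\omega^*Q_h]\lesssim\|\Delta_h\|_q^2\lesssim\|\Delta_h\|_2^{2(1-\delta)}\|h\|_3^{2\delta}.\tag{5}$$
Taking $h=f$ proves the third bound. Taking $h=g-1$ and using (4) proves the first.

For the second bound, note that $|\partial_t\alpha_j|\le|(fg)_u'(Y_j)|+|f(X^u_j)G_j'|$. Apply (5) to $h=fg$, for which
$$\|\Delta_{fg}\|_2\le\|\Delta_f\|_2+\|f\|_3\|\Delta_g\|_6\lesssim v(u)^{1/2}+v_t(u)^{1/6}.$$
By Doob's inequality, the remaining term contributes at most a constant times
$$\big\|\sup_sE[f(B_1)^2\mid B_s]\big\|_{3/2}\,\|\omega^*\|_6\,\|Q_g\|_6\lesssim\|\Delta_g\|_{12}^2\lesssim v_t(u)^{1/6}.$$
Finally, $u\lesssim v(u)$. ∎

**Lemma 8 (large sieve).** *Let $\mathsf S$ be a real random variable, $I$ an interval of length $T$, and $U:I\to L^2$ absolutely continuous. With $\Theta=\int_{-T}^T|Ee^{it\mathsf S}|\,dt$,*
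$$\int_I|E[e^{it\mathsf S}U(t)]|\,dt\le(\Theta/T)^{1/2}\int_I\big(\|U(t)\|_2+T\|U'(t)\|_2\big)dt.$$

*Proof.* If $U$ is constant in $t$, the left side equals $E[U\int_Ia(t)e^{it\mathsf S}dt]$ for some function with $|a|=1$. By Cauchy–Schwarz this is at most $\|U\|_2(T\Theta)^{1/2}$. In general, apply this to the right side of
$$|Ee^{it\mathsf S}U(t)|\le\int_I\big(T^{-1}|Ee^{it\mathsf S}U(s)|+|Ee^{it\mathsf S}U'(s)|\big)ds.\qquad∎$$

## 4. A differential equation for the characteristic function

We need the variance to decrease along the path. To arrange this, we gradually subtract a polynomial approximation of $f$. Choose a real polynomial $p$ close to $f$ in $L^2(\gamma)$, and then fix $\varepsilon$ so small that
$$K\|f(X_j^u)-p_u(Y_j^u)\|_2^2\le(\sigma_0/8)^2\qquad(0\le u\le1).\tag{6}$$
Let $\psi(u)=1-e^{-Au}$, where $A$ is chosen in Lemma 10. Define
$$S_u=(1-E_W)\sum_{j\in\Lambda}\big(f(X^u_j)-\psi(u)p_u(Y^u_j)\big),\qquad s^2(u)=E_WS_u^2,\qquad\Phi(t,u)=E_We^{itS_u}.$$
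Thus $S_0=S-M$. Both $\Phi$ and $s^2$ are continuous at $u=0$: approximate $f$ by bounded continuous functions, and use that the conditional marginals of $X^u$ are fixed.

Put $\beta_j=-it\psi p_u'(Y_j)$. Expanding in Hermite polynomials of $V_j$, write
$$(1-E_W)p_u(Y_j)=V_j\varpi_j-C_u(0)\,\partial_{V_j}\varpi_j,$$
where $\varpi_j$ is a polynomial in $(W_j,V_j)$. We claim that, for $u>0$, $\partial_u\Phi=E_W[e^{itS_u}O]$ with
$$\begin{aligned}O={}&\frac12\sum_{j,l}\Gamma(j-l)(\alpha_j+\beta_j)(\alpha_l+\beta_l)-\varepsilon\sum_j\Big(\alpha_j\beta_j+\frac{\beta_j^2}2\Big)\\&-it\psi'\sum_{j,l}C_u(j-l)\varpi_j(\alpha_l+\beta_l).\end{aligned}\tag{7}$$

Indeed, integrating out $\xi$ gives $\Phi=e^{-itM}E_W\prod_jG_jk_j$, where $k_j=\exp(-it\psi(1-E_W)p_u(Y_j))$. The factors are smooth with polynomially bounded derivatives. By the Gaussian interpolation formula, differentiation in $u$ applies the operator
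$$\partial_u-\frac\varepsilon2\sum_j\partial_j^2+\frac12\sum_{j\ne l}\Gamma(j-l)\partial_j\partial_l$$
to the product. Both $g_u$ and $p_u$ solve $\partial_uh=\frac\varepsilon2h''$, and $E_Wp_u(Y_j)$ does not depend on $u$. Hence
$$\Big(\partial_u-\frac\varepsilon2\partial_j^2\Big)(G_jk_j)=-k_j\Big(\varepsilon G_j'\beta_j+\frac\varepsilon2G_j\beta_j^2+it\psi'G_j(1-E_W)p_u(Y_j)\Big).$$
Integrate the last term by parts using $\varpi_j$. Then restore $\xi$ using $G_j'=\alpha_jg(X^u_j)$. This gives (7).

The estimates below use the following structure. The variable $O$ is a sum of boundedly many expressions $\sum_{j,l}\Gamma_*(j-l)T_{jl}$ with $\|\Gamma_*\|_{\ell^1}\lesssim1$, where $T_{jl}$ is one of
$$\alpha_j\alpha_l\ \ (\text{only for }|j-l|>L),\qquad t\pi_j\alpha_l,\qquad t^2\pi_j\tilde\pi_l.\tag{8}$$
Here $\pi_j,\tilde\pi_j$ are polynomials in $(W_j,Y_j)$ with bounded degrees and coefficients.

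Let $O^0$ be obtained from $O$ by replacing each $\alpha_j$ with $itf_u'(Y_j)$. Set $m=E_WO$, $m^0=E_WO^0$ and $U=O-m$. Then
$$\partial_u\Phi=m\Phi+\mathsf e,\qquad\mathsf e(t,u)=E_W[e^{itS_u}U].\tag{9}$$
Integrate $\partial_u\Phi=E_W[e^{itS_u}O]$ over a compact subinterval of $(0,1]$, divide by $t^2$, and let $t\to0$. Since $\alpha_j/t\to if_u'(Y_j)$ in conditional $L^2$, dominated convergence gives
$$m^0=-\tfrac12t^2(s^2)'(u).\tag{10}$$

**Lemma 9.**

*(a) $\|U\|_2\lesssim\sqrt n\,J$ and $\|\partial_tU\|_2\lesssim(nJ\tilde J)^{1/2}$. This remains true if $j,l$ are restricted to subsets of $\Lambda$.*

*(b) $m$ is $CJ$-regular, as is $\sum_{j\in\Lambda'}E_W|G_j'|^2$ for any $\Lambda'\subset\Lambda$. Both $s^2(0)$ and $s^2(1)$ are $C$-regular.*

*(c) $\int_0^uE|m-m^0|\lesssim t\,x(t,u)$.*

*Proof.* (a) By (2) and the bound $E[|\pi_j|^2\mid Y_l]\lesssim\omega(Y_l)$, each term in (8) has $L^2$ norm $\lesssim J$. Its $t$-derivative has norm $\lesssim(J\tilde J)^{1/2}$. Apply Lemma 5(a) for each value of $j-l$, and sum against $|\Gamma_*|$.

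(b) The first two claims follow by integrating out $\xi$ and using Lemma 6(a) and Cauchy–Schwarz. In the same way, (10) and the third bound of Lemma 7 show that $s^2(0)-s^2(1)$ is $C$-regular. Given $W$, the summands of $S_1$ are finitely dependent, because $\rho'$ has finite support. Apply Lemma 6(a) to the first and second conditional moments that make up $s^2(1)$.

(c) First replace $\alpha_j$ by $G_j'$ in (8). We have $|\alpha_j-G_j'|\le t|f(X^u_j)G_j'|$. By (2) and Hölder's inequality with exponents $2,3,6$, the $L^1$ error in each term is $\lesssim t(E|G_j'|^2+t^2)$.

Next, given $W$, integrate by parts against the nondegenerate density of $(V_j,V_l)$, or of $V_j$ if $j=l$. This replaces $G'$ by $G-1$, and $itf_u'$ by $itf_u$, with the same polynomial weight in both cases. We have
$$|G_j-1|\le t\,|f|_u(Y_j),\qquad|G_j-1-itf_u(Y_j)|\le t^2(f^2)_u(Y_j).$$
By (2) and $f^2\in L^{3/2}$, replacing $G'$ by $itf_u'$ changes each conditional expectation by $O(t^3)$ in $L^1$.

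Thus $E|m-m^0|\lesssim nt(E|G_j'|^2+t^2)$. Integrate using (3) and (4). ∎

**Lemma 10.** *Let $\sigma(u)^2=Es^2(u)/n$. One can choose $A$ and $u_0>0$ so that $\sigma(1)\le\sigma_0/4$, and $\sigma(u')\le\sigma(u)$ whenever $u\le u_0$ and $u\le u'\le1$.*

*Proof.* Use (10). By the integration by parts in Lemma 9(c), the first line of (7) contributes at most a constant $B$ in absolute value to $(\sigma^2)'$. Since $0\le\psi\le1$, this constant does not depend on $A$. The second line contributes $-2\psi'n^{-1}E[S_u\sum_jp_u(Y_j)]$.

Now $\psi'=A(1-\psi)$. By (6) and Lemma 5(a), the variable $(1-\psi)(1-E_W)\sum_jp_u(Y_j)$ is within $\sigma_0\sqrt n/8$ of $S_u$ in $L^2$. Therefore
$$(\sigma^2)'\le B-2A\sigma(\sigma-\sigma_0/8).$$
For large $A$, this is at most $-A\sigma^2/2$ wherever $\sigma\ge\sigma_0/4$. Since $\sigma(0)\lesssim1$, we can take $A$ so large that $\sigma$ decreases to $\sigma_0/4$ before time 1. It cannot exceed that level afterwards.

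Finally, $\sigma^2$ has a bounded Lipschitz constant and $\sigma(0)\ge\sigma_0$ by (1). So $\sigma\ge\sigma_0/2$ on a fixed interval $[0,u_0]$. ∎

## 5. A conditional Berry–Esseen theorem

By (1) and Lemma 10, $b^2:=s^2(0)-s^2(1)$ has mean $\gtrsim n$. Conditioning on $(W,Y^1)$ gives $Es^2(1)\ge nv(1)\gtrsim n$. By Lemmas 6(b) and 9(b), there is therefore an event $\mathcal G\in\sigma(W)$ with $P(\mathcal G^c)\lesssim n^{-8}$ on which
$$b^2\gtrsim n,\qquad s^2(1)\gtrsim n,\qquad|s^2-Es^2|\le\tfrac12Es^2.$$

**Proposition 11.** *We have*
$$E\big[1_{\mathcal G}\,d_K\big(\operatorname{Law}(S\mid W),N(M,s^2)\big)\big]\lesssim n^{-1/2}.$$
*If $f\in\mathbb D^{1,4}$, the same holds for $d_{TV}$.*

When $W=0$, this proves Theorem 1 and the case $d=1$ of Theorem 2.

### Step 1. Damping

Put $c_*=1/(8K)$. Let $u_*=u_*(t)$ be the largest $u\le1$ with $x(t,u)\le(8/c_*)\log n$. Partition $\Lambda$ into three sets $\Lambda_1,\Lambda_2,\Lambda_3$, each of size at least $n/4$. Let $\mathcal G_t\in\sigma(W)$ be the event
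$$\int_0^{u_*}\Big(|m-Em|+\sum_{a=1}^3\Big|\sum_{j\in\Lambda_a}(E_W-E)|G_j'|^2\Big|\Big)du\le1.$$
By Lemmas 6, 7 and 9(b), this integral has $L^{16d}$ norm $\lesssim n^{\delta-1/(2d)}\log n$. Hence $P(\mathcal G_t^c)\lesssim n^{-4}$.

On $\mathcal G_t$, Lemma 5(b) and (3) give, for each $a$ and all $u$,
$$|\Phi(t,u)|\le\Big(E_W\prod_{j\in\Lambda_a}|G_j|^2\Big)^{1/2}\lesssim e^{-c_*x(t,u\wedge u_*)}.\tag{11}$$

Split $U$ into nine parts according to the sets containing $j$ and $l$. Each part is free of the variables $\xi$ in at least one of the three sets. Integrate those out, and apply Cauchy–Schwarz, (11) and Lemma 9(a). This gives
$$E\big[1_{\mathcal G_t}|\mathsf e(t,u)|\big]\lesssim e^{-c_*x(t,u)}\sqrt n\,J\qquad(u\le u_*).\tag{12}$$

Let $u\le u_0$ and $u\le u'\le u_*$. On $\mathcal G_t$, equation (10) and Lemmas 9(c) and 10 give $-\operatorname{Re}\int_u^{u'}m\le1+Ct\,x(t,u')$. After decreasing $t_0$, we obtain
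$$\big|e^{-\int_u^{u'}m}\big|\lesssim e^{\delta c_*x(t,u')}.\tag{13}$$
Solving (9) gives
$$\Phi(t,u)=\Phi(t,u_*)e^{-\int_u^{u_*}m}-\int_u^{u_*}\mathsf e(t,u')e^{-\int_u^{u'}m}\,du'.\tag{14}$$

### Step 2. A bound with a small power loss

Define
$$\mathcal E(t,u)=1_{\{u\le u_*\}}\,e^{\delta c_*x(t,u)}\,E\big[1_{\mathcal G_t}|\mathsf e(t,u)|\big].$$
Use (12) and Lemma 7 on each set $\{u:k\le x(t,u)<k+1\}$, and sum over $k$. For every $\lambda\ge0$ we get
$$\int_{\{u:\,x(t,u)\ge\lambda\}}\mathcal E(t,u)\,du\lesssim n^{-1/2}\tau^{2\delta}e^{-c_*\lambda/4}.\tag{15}$$
It follows that
$$E|\Phi(t,u)|\lesssim e^{-c\tau^2}+n^{\delta-1/2}\qquad(u\le u_0,\ t\le t_0).\tag{16}$$
Indeed, $x(t,u_*)$ equals either $(8/c_*)\log n$ or $x(t,1)\asymp\tau^2$. For $u\ge u_*$, use (11). For $u<u_*$, use (11) and (13)–(15).

### Step 3. Removing the loss

We prove that
$$\int_0^{t_0/3}\int_0^1\mathcal E(t,u)\,du\,\frac{dt}t\lesssim n^{-1/2}.\tag{17}$$
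Bounded values of $t\sqrt n$ are covered by (15) with $\lambda=0$. Consider a dyadic interval $[t_1,2t_1]$ with $t_1\le t_0/3$, and now write $\tau=t_1\sqrt n$, which we may assume large. It suffices to show that the average of $\int\mathcal E\,du$ over this interval is $\lesssim n^{-1/2}\tau^{-c}$.

Put $\lambda=(4/c_*)\log\tau$, and choose $u_1$ with $v(u_1)=\tau^{-1/2}$. For large $\tau$ this is possible, and $u_1\le u_0$. We divide the pairs $(t,u)$ into three regions.

**(i) $x(t,u)>\lambda$.** By (15), the contribution is $\lesssim n^{-1/2}\tau^{2\delta-1}$.

**(ii) $x(t,u)\le\lambda$ and $u>u_1$.** Let $\Xi_u$ be the difference of two copies of $f(X_j^u)$ that are independent given $Y_j^u$. For every real $s$,
$$2v_s(u)=\|e^{is\Xi_u}-1\|_2^2,\qquad2v(u)=E\Xi_u^2.$$
Consequently, at fixed $u$,
$$v_{s-s'}^{1/2}\le v_s^{1/2}+v_{s'}^{1/2},\qquad|v_s^{1/2}-v_{s'}^{1/2}|\le|s-s'|v^{1/2},\qquad v_s\ge s^2v-C|s|^3.\tag{18}$$

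In this region, $t$ belongs to $\mathcal B=\{t\in[t_1,2t_1]:x(t,u_1)\le\lambda\}$. If $t,t'\in\mathcal B$ and $|t-t'|\le c\tau^{-1/2}$, then (18) gives
$$\tfrac12(t-t')^2\tau^{-1/2}\le v_{t-t'}(u_1)\le4\lambda/n.$$
Covering $[t_1,2t_1]$ by $O(\tau^{1/2})$ intervals of length $c\tau^{-1/2}$ shows that $|\mathcal B|/t_1\lesssim\lambda^{1/2}\tau^{-1/4}$. By (15), the contribution is $\lesssim n^{-1/2}\lambda^{1/2}\tau^{2\delta-1/4}$.

**(iii) $x(t,u)\le\lambda$ and $u\le u_1$.** Cover $[t_1,2t_1]$ by adjacent closed intervals $I\subset[t_1,3t_1]$ of length $T=\tau^{1/8}/\sqrt n$. Let $u_I$ be the largest $u\le u_1$ such that $x(t,u)\le\lambda$ for some $t\in I$. By (18), $x(t,u_I)^{1/2}\le\lambda^{1/2}+1$ for *every* $t\in I$. Since $n\ge\tau^2$, Lemma 7 gives, for all $t\in I$,
$$\int_0^{u_I}J\lesssim n^{-1}\tau^{2\delta}\lambda,\qquad\int_0^{u_I}\tilde J\lesssim\tau^{-1/4}.$$
Lemma 9(a) and Cauchy–Schwarz then give
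$$\int_0^{u_I}\big(\|U\|_2+T\|\partial_tU\|_2\big)du\lesssim n^{-1/2}\tau^{2\delta}\lambda.$$

The variable $S_u$ does not depend on $t$, so Lemma 8 applies to it conditionally on $W$. By (16), $E\Theta/T\lesssim\tau^{-1/8}$. Using Cauchy–Schwarz in $W$, we obtain
$$\int_0^{u_I}\int_IE|\mathsf e(t,u)|\,dt\,du\lesssim T\,n^{-1/2}\tau^{2\delta-1/16}\lambda.$$
In this region $e^{\delta c_*x}\le\tau^{4\delta}$. Its contribution to the average is therefore $\lesssim n^{-1/2}\tau^{6\delta-1/16}\lambda$.

All three contributions decay like a power of $\tau$, which proves (17).

### Step 4. Conclusion

On $\mathcal G$, the conditional density of $S_1+b\mathcal N$ is $O(n^{-1/2})$. By Esseen's smoothing inequality, its conditional Kolmogorov distance from $S_0$ is at most a constant times
$$n^{-1/2}+\int_0^{t_0/3}\big|\Phi(t,0)-\Phi(t,1)e^{-t^2b^2/2}\big|\frac{dt}t.\tag{19}$$
The difference in the integrand is at most $2ts$. The events $\mathcal G_t^c$ therefore contribute $O(n^{-3/2})$ in expectation.

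On $\mathcal G\cap\mathcal G_t$, use (14) with $u=0$. Its integral term contributes $O(n^{-1/2})$, by (13) and (17). It remains to compare $\Phi(t,u_*)e^{-\int_0^{u_*}m}$ with $\Phi(t,1)e^{-t^2b^2/2}$.

* If $u_*<1$, both are $O(n^{-4})$ by (11) and (13). By (4), this case requires $t\gtrsim n^{-1/2}$.
* If $u_*=1$, use $t^2b^2/2=\int_0^1m^0$. By (11), (13) and Lemma 9(c), the expected difference is $\lesssim nt^3e^{-cnt^2}$.

Thus (19), multiplied by $1_{\mathcal G}$, has expectation $O(n^{-1/2})$.

For a centered field on $\mathbb Z^\nu$ with a fixed finite range of dependence, the Kolmogorov distance of the standardized sum from $\mathcal N$ is at most a constant times the sum of third absolute moments, divided by the cube of the standard deviation [CS, Theorem 2.6]. Apply this to $S_1$ given $W$. On $\mathcal G$, its distance from $N(0,s^2(1))$ has expectation $O(n^{-1/2})$. Adding $b\mathcal N$ does not increase the distance. This proves the first assertion of Proposition 11.

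For the second, use the Malliavin–Stein bound [NP1, Theorem 5.1.3], [N, Theorem 5.2] with respect to $Z$, given $W$. With $\mathsf L$ the Ornstein–Uhlenbeck generator, it bounds the total variation distance by $2s^{-2}(\operatorname{Var}_W\mathsf T)^{1/2}$, where
$$\mathsf T=\langle DS,-D\mathsf L^{-1}S\rangle=\sum_{j,l}\rho_Z(j-l)f'(X_j)h_l,\qquad h_l=\int_0^\infty e^{-z}e^{z\mathsf L}f'(X_l)\,dz.$$
Here $h_l$ is a function of $(W_l,Z_l)$ with $\|h_l\|_4\le\|f'\|_4$. Lemma 5(a) at $u=0$ gives $E\operatorname{Var}_W\mathsf T\lesssim n$. ∎

## 6. Long memory: proof of Theorem 2

Let $d\ge2$. Write $\bar M=M/\sqrt n$, $\mu=E\bar M^2$ and $s^2/n=\sigma^2+\Delta$, where $\sigma=\sigma(0)$. Put $\tilde\Delta=\Delta1_{\mathcal G}$. By Proposition 11, at a cost $O(n^{-1/2})$ in the relevant distance, we may replace $S/\sqrt n$ by
$$F^*=\bar M+(\sigma^2+\tilde\Delta)^{1/2}\mathcal N.$$
Note that $\sigma^2+\mu=\operatorname{Var}S/n$.

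We use iterated integration by parts, as in [BBNP]. On the Gaussian space of $W$, let $\mathcal TU=\langle D\bar M,-D\mathsf L^{-1}U\rangle$. For real $\tau$,
$$E[Ue^{i\tau\bar M}]=EU\,Ee^{i\tau\bar M}+i\tau E[(\mathcal TU)e^{i\tau\bar M}].\tag{20}$$
Let $\Delta_1$ be the first-chaos part of $\Delta$. Lemmas 6(b) and 9(b) give
$$\|\Delta\|_4^2\lesssim r_2,\qquad\|\Delta-\Delta_1\|_2\lesssim r_2.\tag{21}$$

**Lemma 12.** *Let $\kappa=E\mathcal T^2\bar M=\frac12E\bar M^3$. Then*
$$\|\mathcal T^3\bar M\|_2+\|\mathcal T^2\Delta_1\|_2\lesssim r_2+r_4,\qquad|\kappa|\lesssim r_2+r_3.$$
*If $d=2$, then $\kappa=\sqrt2\,c_2^3r_3+O(n^{-1/2})$.*

*Proof.* If $W=0$, then $\rho\in\ell^1$ and the claims are immediate. Otherwise let $\eta_0=\rho_W(0)\le\eta$, and write $W_j=\sqrt{\eta_0}\,I_1(e_j)$ with unit vectors $e_j$. Then
$$\bar M=\sum_{q\ge d}c_q\eta_0^{q/2}\frac{I_q(k_q)}{\sqrt{q!}},\qquad k_q=n^{-1/2}\sum_je_j^{\otimes q}.$$
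Let $B_a=(\langle e_j,e_l\rangle^a)$, with $B_0$ the all-ones matrix. For $a\ge d$, the absolute row sums of $B_a$ are uniformly bounded. In particular $\|k_q\|\lesssim1$. Also $\eta_0^aB_a\le R_a$ by Schur's product theorem.

*Reduction to diagrams.* By the product formula, $\mathcal T^m\bar M$ is a sum over connected diagrams with $m+1$ vertices. The vertices carry tensors $k_q$, some of whose indices are contracted in pairs. With the normalization $I_q/\sqrt{q!}$, an $r$-fold contraction of orders $q,q'$ has coefficient at most
$$\Big[\tbinom qr\tbinom{q'}r\tbinom{q+q'-2r}{q-r}\Big]^{1/2}\le2^{q+q'}.$$
Symmetrization only averages diagrams. Since $8\sqrt{\eta_0}<1/2$, the coefficients are absolutely summable for $m\le3$. The same holds for $\mathcal T^2\Delta_1$. It therefore suffices to bound the norms of the diagrams uniformly.

*Two vertices.* Let $\chi$ be the supremum of $\|k_{r+a}\otimes_rk_{r+b}\|$ over $r\ge1$, $a+b\ge1$ and $r+a,r+b\ge d$. The square of this norm is $n^{-2}\operatorname{Tr}(B_aB_rB_bB_r)$.

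If $a=0$, then $r\ge d$, and the square is $\lesssim n^{-2}\sum_{j,l}|B_b(j,l)|$. This is $\lesssim r_2$ in general, and $\lesssim r_2^2$ if $b\ge2$.

If $a,b\ge1$, Cauchy–Schwarz reduces us to $n^{-2}\operatorname{Tr}((B_rB_a)^2)$. When $\max(r,a)\ge d$, this is $\lesssim n^{-2}\|B_1\|_{HS}^2\lesssim r_2^2$. Otherwise it is $\lesssim r_4$, because this trace is monotone in each positive semidefinite argument. Hence $\chi^2\lesssim r_2+r_4$.

Each diagram of $\mathcal T^2\Delta_1$ is such a two-vertex tensor contracted with the kernel of $\Delta_1$. Its norm is at most $\chi\|\Delta_1\|_2\lesssim r_2+r_4$.

*Four vertices.* A connected graph on four vertices either has a perfect matching or is a star.

* With a perfect matching, contract the two matched pairs first. Each retains an index, by connectivity. The norm is at most $\chi^2$.
* In a star with a fully contracted leaf, contract that leaf first. This is the case $a=0$, $b\ge2$ above, so the norm is $\lesssim r_2$.
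* In any other star, each leaf acts as an operator of norm at most $\|k_q\otimes_rk_q\|^{1/2}\le\chi^{1/2}$. Contracting one leaf with the center and then attaching the other two gives the bound $\chi^2$.

*Three vertices.* The diagrams contributing to $\kappa$ equal $n^{-3/2}\operatorname{Tr}(B_aB_bB_c)$, where any two of $a,b,c$ have sum at least $d$. If one index is at least $d$, Hölder's inequality bounds this by $Cn^{-1/2}$.

Otherwise all indices lie in $\{1,\dots,d-1\}$. Replace $\eta_0^aB_a$ by $R_a$, one factor at a time. The difference has bounded operator norm, since $|\rho^a-\rho_W^a|\le a|\rho_Z|$. Of the other two factors, one has index at least $d/2$ and so has Hilbert–Schmidt norm $\lesssim\sqrt n$. The other has Hilbert–Schmidt norm at most $nr_2$. Each replacement thus costs $O(r_2)$.

For $d=2$, the only triple of this last kind is $(1,1,1)$. It comes from the second chaos and contributes $\sqrt2c_2^3n^{-3/2}\operatorname{Tr}((\eta_0B_1)^3)$ to $\kappa$. ∎

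Let $\phi(\tau)=Ee^{i\tau\bar M}$. Since $E\mathcal T\Delta_1=0$ for $d\ge2$, repeated use of (20) gives
$$\phi'=-(\mu\tau+i\kappa\tau^2)\phi+\tau^3E[(\mathcal T^3\bar M)e^{i\tau\bar M}],\qquad E[\Delta_1e^{i\tau\bar M}]=-\tau^2E[(\mathcal T^2\Delta_1)e^{i\tau\bar M}].$$
Solve the first equation, and use Lemma 12, (21) and $\|\Delta-\tilde\Delta\|_2\lesssim n^{-2}$. It follows that the functions
$$\phi(\tau)-e^{-\mu\tau^2/2-i\kappa\tau^3/3}\qquad\text{and}\qquad E[\tilde\Delta e^{i\tau\bar M}],$$
together with their first derivatives, are $\lesssim(r_2+r_4)(1+|\tau|)^C$.

Now $Ee^{i\tau F^*}=e^{-\sigma^2\tau^2/2}E[e^{i\tau\bar M}e^{-\tau^2\tilde\Delta/2}]$ and $|\tilde\Delta|\le\sigma^2/2$. Expand the last exponential to first order. The remainder and its derivative are $\lesssim\Delta^2(1+\tau^4)e^{\sigma^2\tau^2/4}$. By (21),
$$Ee^{i\tau F^*}=e^{-(\sigma^2+\mu)\tau^2/2-i\kappa\tau^3/3}+\mathcal R(\tau),\qquad|\mathcal R|+|\mathcal R'|\lesssim(r_2+r_4)e^{-c\tau^2}.\tag{22}$$
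Apply the inequality $\|h\|_{L^1}\lesssim\|\hat h\|_{L^2}+\|\hat h'\|_{L^2}$ to the difference of densities. This gives
$$d_{TV}\big(F^*,N(0,\sigma^2+\mu)\big)\lesssim r_2+r_3+r_4,$$
and proves parts 1 and 2.

For part 3, we have $r_2\asymp n^{-1/2}\le r_3=n^{-3/2}\operatorname{Tr}(R_1^3)$ and $r_4\le r_3^{4/3}$. Moreover $r_3\lesssim\|R_1\|_{op}/\sqrt n\to0$, uniformly in $\Lambda$, because $\rho\in\ell^2$. This gives the upper bound.

For the lower bound, integrate the imaginary part of (22) against $\tau e^{-\tau^2/2}$. We obtain
$$\big|E[F^*e^{-(F^*)^2/2}]\big|\ge c|\kappa|-C(|\kappa|^3+r_2+r_4)\ge c'r_3-C'n^{-1/2}.$$
The function $ye^{-y^2/2}$ is odd and has bounded variation. The left side is therefore at most a constant times the Kolmogorov distance from $F^*$ to any centered normal law. ∎

## 7. Condition (S) and the optimal exponents

**A sufficient condition for (S).** Let $\rho\in\ell^d$ with $d\ge2$, and suppose that the spectral density $w$ is continuous off a finite set. Let $0\le\chi_h\le1$ be an even sum of rescaled smooth bumps of width $h$, equal to 1 near that set.

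The Fourier coefficients of $\chi_h$ are bounded in $\ell^1$ and tend to 0 in $\ell^d$ as $h\to0$. Approximating $\rho$ by finitely supported sequences shows that the coefficients of $w\chi_h$ tend to 0 in $\ell^d$. The continuous function $w(1-\chi_h)$ can be approximated uniformly from below by smooth even functions $w_Z\ge0$. The coefficients of the error are small in $\ell^2$, hence in $\ell^d$. This proves (S).

**Proof of Corollary 3.** We have $\Sigma_s\lesssim1+n^{1-s\zeta}$, with a logarithm when $s\zeta=1$. We omit these logarithms. First,
$$r_2\le(\Sigma_2/n)^{1/2}\lesssim n^{-1/2}+n^{-\zeta}.$$

For $r_3$, put $s=(a+b+c)/2$, so that $a,b,c\le s$. Young's convolution inequality bounds the corresponding term by $n^{-1/2}\Sigma_s^2$. For even $d$ we have $s\ge3d/4$, so
$$r_3\lesssim n^{-1/2}+n^{3(1-d\zeta)/2}.$$
For odd $d$ we have $s\ge(3d+1)/4$, so
$$r_3\lesssim n^{-1/2}+n^{3(1-d\zeta)/2-\zeta/2}\lesssim n^{-1/2}+n^{2(1-d\zeta)}+n^{-2\zeta}.$$

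For $r_4$, after taking absolute values we may assume that $a+b=d$ and $a\ge b$. Young's inequality gives the bound $n^{-1}\Sigma_{2d/3}^3$ if $a\le2d/3$. If $a>2d/3$, so that $2b<a$, it gives $n^{-1}\Sigma_a^2\Sigma_{2b}$. In both cases
$$r_4\lesssim n^{-1}+n^{-2\zeta}+n^{2(1-d\zeta)}.$$
This proves the upper bound.

If $\zeta\ge1$, then $\mathfrak e=1/2$, which is optimal for independent variables. If $1/d<\zeta<1$, let $X$ be fractional Gaussian noise with Hurst index $1-\zeta/2$, and let $f=H_d+H_{d+1}$. Then $\rho(k)\asymp(1+|k|)^{-\zeta}$, and every term in the diagram formula for the cumulants of $F$ is nonnegative. We keep the following terms.

* The diagonal terms give $\kappa_3(F)\gtrsim n^{-1/2}$.
* For even $d$, the triangle with edge multiplicities $d/2$ gives $\kappa_3(F)\gtrsim n^{3(1-d\zeta)/2}$.
* The four-cycle with multiplicities $1,d-1,1,d-1$ gives $\kappa_4(F)\gtrsim n^{2(1-d\zeta)}$.
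* The path with multiplicities $d,1,d$ gives $\kappa_4(F)\gtrsim n^{-2}\sum_{j,l}\rho(j-l)\gtrsim n^{-\zeta}$.

By hypercontractivity, every moment of $F$ is bounded in $n$. Truncation then gives $\kappa_3(F)+\kappa_4(F)\le C_\epsilon\,d_K(F,\mathcal N)^{1-\epsilon}$ for every $\epsilon>0$. Hence $d_K(F,\mathcal N)\ge n^{-\mathfrak e-o(1)}$. ∎
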